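\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Sc}{\mathcal S}
\newcommand{\J}{\mathcal J}
\newcommand{\eps}{\varepsilon}
\newcommand{\pO}{\partial\Omega}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Control of underwater vehicles in viscous fluids]{Control of underwater vehicles in viscous fluids:\\ global controllability in any time with one input}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study a rigid vehicle in a three-dimensional fluid governed by the Navier--Stokes equations. The fluid adheres to the hull, except on a small patch where its relative velocity is a fixed vector field multiplied by one scalar control. For every smooth hull and every patch, we construct a nonempty open set of such vector fields for which the position, the attitude and the velocities of the vehicle are globally exactly controllable in any time, in the class of Leray--Hopf solutions. The viscosity and the initial flow, of finite energy, are arbitrary. The proof rests on a formula for the thrust of a rapidly modulated jet, with an error bound that is uniform in the Reynolds number. It shows that the frequency content of the input selects the direction of the force and of the torque.
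\end{abstract}

\maketitle

\section{Introduction}

The controllability of a vehicle propelled through its hull has mostly been studied in two limiting regimes, in which either the viscosity or the inertia of the fluid is discarded.

For a perfect fluid, Glass and Rosier \cite{GR} proved that a planar boat is locally controllable with two inputs. Lecaros and Rosier \cite{LR1} considered a submarine in a potential flow. They showed that the linear test requires six inputs, gave conditions for local controllability with four or three, and observed that an axisymmetric vehicle is never controllable. They extended their local result to flows with vorticity in \cite{LR2}. For a Stokes fluid, San Mart\'in, Takahashi and Tucsnak \cite{STT} obtained controllability with finitely many inputs, and Sigalotti and Vivalda \cite{SV} showed that three suffice generically. All these results rest on a finite-dimensional model.

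Our purpose is to treat the full Navier--Stokes equations with the no-slip condition, where no such model is available. We prove that \emph{a single scalar input, acting on an arbitrarily small part of an arbitrary hull, steers the twelve coordinates of the vehicle from any state to any other in any prescribed time} (Theorem \ref{main}). No smallness is required of the initial flow, of the target, or of the Reynolds number.

The system is the following. In a frame attached to the vehicle and centered at its center of mass, the vehicle fills the closure $\Sc$ of a smooth bounded domain, and the fluid, of density $1$ and viscosity $\mu>0$, fills the connected set $\Omega=\R^3\setminus\Sc$. The point $y$ of this frame is located at $Q(t)y+h(t)$, where $g=(h,Q)\in \mathrm{SE}(3)$. The fluid velocity $v$, the pressure $p$ and the linear and angular velocities $l,r$ of the vehicle, all expressed in the moving frame, satisfy
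\begin{align}
&\partial_t v+((v-l-r\times y)\cdot\nabla)v+r\times v=\dv\mathbb T,\qquad \dv v=0 &&\text{in }\Omega,\label{s1}\\
&v=l+r\times y+v_* &&\text{on }\pO,\\
&m_0(l'+r\times l)=\int_{\pO}\big(\mathbb Tn-(v_*\cdot n)v\big),\\
&J_0r'+r\times J_0r=\int_{\pO}y\times\big(\mathbb Tn-(v_*\cdot n)v\big),\\
&h'=Ql,\qquad Q'=QS(r),\label{s5}
\end{align}
with the fluid at rest at infinity. Here $\mathbb T=2\mu Dv-p\,\mathrm{Id}$, $Dv$ is the symmetric part of $\nabla v$, $S(r)y=r\times y$, and $n$ is the unit normal \emph{pointing into the fluid}. The mass $m_0$ is positive and the inertia matrix $J_0$ is symmetric positive definite. This is the standard model of self-propulsion \cite{Galdi99,HST,NRS}. Unlike the inviscid model of \cite{LR1}, it contains the momentum $(v_*\cdot n)v$ carried through the hull.

The control has the form
\begin{equation}\label{s6}
v_*(t,y)=\sum_{j=1}^m w_j(t)\chi_j(y).
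\end{equation}
Each $\chi_j$ is a \emph{profile}, by which we mean a field $\chi\in C^\infty(\pO;\R^3)$ whose normal part $\chi_n=\chi\cdot n$ satisfies $\int_{\pO}\chi_n=0$.

Steady solutions of this system were constructed in \cite{Galdi99,NRS}, and weak unsteady solutions were studied in \cite{Silvestre}. Hishida, Silvestre and Takahashi \cite{HST} showed that six profiles supported in a given patch can sustain a prescribed small steady motion. Other results for a solid in a Navier--Stokes fluid use infinite-dimensional controls located away from the solid. Boulakia and Guerrero \cite{BG} proved local null controllability in dimension three. Following the inviscid result \cite{GKS}, Kolumb\'an \cite{Kolumban} obtained the global controllability of the solid in small time, in dimension two and with Navier slip conditions. He lists dimension three and the no-slip condition as open problems.

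As in \cite{Coron,CMS,Kolumban}, we use short and strong controls, for which the effective viscosity is small. It is not known whether the inviscid limit holds under the no-slip condition, and we do not use it. Instead, we note that potential flows solve the Navier--Stokes equations, so that the boundary layer is driven only by the tangential mismatch $\sigma$ between the profile and the potential flow it generates. We build a profile with $\chi_n$ of order one and $|\sigma|\le\eta$ on the whole hull. Its thrust is linear in $\sigma$, up to an error $O(\eta^{4/3})$ which holds whether or not the layer is stable. When the input is modulated on the time scale of the layer, the local thrust depends nonlinearly on the blowing rate $\chi_n$, in a different way for each frequency. Six frequencies then play the role of six inputs.

Section 2 introduces the decomposition of the fluid velocity and the weak solutions. Section 3 contains the control results. We first show that the six-input rank condition of \cite{LR1} implies global controllability in a viscous fluid (Theorem \ref{six}). We then compute the thrust of a modulated jet and prove the main result. Section 4 gives two examples, and the Galerkin scheme is described in the Appendix.

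\section{Equations of the motion in the viscous case}

\subsection{Function spaces}
We consider fields $u\in L^2(\R^3)^3$ that coincide in $\Sc$ with a rigid field $u_S(y)=l_u+r_u\times y$. We regard $u_S$ as defined on $\R^3$, and we set $\xi_u=(l_u,r_u)$. The space $\R^6$, with canonical basis $(e_i)$, carries the maximum norm. Let
\[
\langle u,v\rangle=\int_\Omega u\cdot v+m_0\,l_u\cdot l_v+J_0r_u\cdot r_v,\qquad \|u\|^2=\langle u,u\rangle .
\]
Traces on $\pO$ are taken from the fluid side, and $\|\nabla u\|$ is the $L^2$ norm of the gradient computed separately in $\Omega$ and in $\Sc$. Let $H$ be the space of such fields that are divergence free in $\R^3$, and let
\[
V=H\cap H^1(\R^3)^3,\qquad V_1=\{\varphi\in V;\ |y|\,\nabla\varphi\in L^2\}.
\]
On $\pO$ we have $(u-u_S)\cdot n=0$ if $u\in H$, and $u=u_S$ if $u\in V$.

The compactly supported smooth fields of $V$ are dense in $H$ and in $V$. Indeed, after subtracting such a field equal to $u_S$ near $\Sc$, this is the classical density theorem for exterior domains \cite[Chapter III]{GaldiBook}.

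We introduce the forms $a(u,\varphi)=2\int_\Omega Du:D\varphi$ and
\[
b(u,v,\varphi)=\int_\Omega\Big(\big((u-u_S)\cdot\nabla\big)\varphi\cdot v-(r_u\times v)\cdot\varphi\Big)-m_0(r_u\times l_v)\cdot l_\varphi-(r_v\times J_0r_u)\cdot r_\varphi .
\]
We have $a(u,u)=\|\nabla u\|^2$ for $u\in V$. If the three fields are in $H^1(\Omega)$, if $\dv u=0$ in $\Omega$ and if the integrals converge, an integration by parts gives
\begin{equation}\label{skew}
b(u,v,\varphi)+b(u,\varphi,v)=-\int_{\pO}\big((u-u_S)\cdot n\big)\,v\cdot\varphi .
\end{equation}

\subsection{Decomposition of the fluid velocity}
All the harmonic functions below vanish at infinity and have zero flux through $\pO$. Their derivatives of order $k\ge0$ are therefore $O(|y|^{-2-k})$.

For $1\le i\le 6$, let $R_i$ be the rigid field with $(l,r)=e_i$, and let $\phi_i$ be the Kirchhoff potential, which is harmonic in $\Omega$ with $\partial_n\phi_i=R_i\cdot n$. Let $\Xi_i\in H$ be equal to $\nabla\phi_i$ in $\Omega$ and to $R_i$ in $\Sc$. Its jump
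\[
\tau_i=(\nabla\phi_i-R_i)|_{\pO}
\]
is a tangential field. The matrix $\J=(\langle\Xi_i,\Xi_j\rangle)_{i,j}$ is positive definite. For $u\in H$ and $\phi\in H^1(\Omega)$, the integral $\int_\Omega u\cdot\nabla\phi=-\int_{\pO}\phi\,u_S\cdot n$ depends on $u$ only through $\xi_u$. Hence
\begin{equation}\label{impulse}
\langle u,\Xi_i\rangle=(\J\xi_u)_i\qquad\text{for all }u\in H.
\end{equation}

Given a profile $\chi$, let $\psi$ be harmonic in $\Omega$ with $\partial_n\psi=\chi_n$, and set
\[
C(\chi)=\Big(\int_{\pO}\phi_i\chi_n\Big)_{1\le i\le6},\qquad
P=P_\chi=1_\Omega\nabla\psi+\sum_{i=1}^6\big(\J^{-1}C(\chi)\big)_i\,\Xi_i .
\]
Then $\xi_P=\J^{-1}C(\chi)$ and $(P-P_S)\cdot n=\chi_n$. Since $\int_\Omega\nabla\psi\cdot\nabla\phi_i=-C(\chi)_i$, the field $P$ is orthogonal to each $\Xi_i$, and hence to $H$. The \emph{slip} of $\chi$ is the tangential field
\[
\sigma=\sigma_\chi=\chi-(P-P_S)|_{\pO}.
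\]
By elliptic regularity, $\chi\mapsto\sigma_\chi$ is continuous from $C^4$ to $C^3$. As the Neumann-to-Dirichlet map is bounded from $L^2(\pO)$ to $H^1(\pO)$, we also have
\begin{equation}\label{NtD}
\|P\|_{L^2(\pO)}+|\xi_P|\le K\|\chi_n\|_{L^2(\pO)},
\end{equation}
where $K$ depends only on the vehicle.

The next lemma says that $w(t)P$ is an exact solution when the slip vanishes.

\begin{lemma}\label{potential}
For all $\varphi\in V$, we have $\langle P,\varphi\rangle=a(P,\varphi)=b(P,P,\varphi)=0$.
\end{lemma}

\begin{proof}
The three expressions are continuous on $V$, so we may take $\varphi$ smooth and compactly supported. We have seen that the first one vanishes. A direct computation gives
\[
b(P,P,\varphi)=\int_\Omega P\otimes P:D\varphi-\big\langle P,\,(P_S\cdot\nabla)\varphi-r_P\times\varphi\big\rangle .
\]
The last term vanishes, because the Lie bracket $(P_S\cdot\nabla)\varphi-r_P\times\varphi$ of $P_S$ and $\varphi$ belongs to $H$.

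In $\Omega$ we have $\Delta P=0$, and $(P\cdot\nabla)P$ is a gradient. Thus $a(P,\varphi)$ and $\int_\Omega P\otimes P:D\varphi$ vanish when $\xi_\varphi=0$, and they depend only on $\xi_\varphi$. We may therefore replace $\varphi$ by
\[
\varphi_R=\tfrac12\curl\big(\zeta(y/R)(l_\varphi\times y-|y|^2r_\varphi)\big),
\]
where $R$ is large and $\zeta\in C_c^\infty(\{|y|<2\})$ equals $1$ on the unit ball. The tensor $D\varphi_R$ is bounded and supported in $\{R\le|y|\le2R\}$. Both integrals are then $O(1/R)$, so they are zero.
\end{proof}

We also need fields concentrated near the hull. Let $z$ be the distance to $\Sc$. It is smooth in a collar $\{0\le z\le z_0\}\subset\overline\Omega$, in which $n=\nabla z$ and functions on $\pO$ are extended as constants along the normals. For a smooth tangential field $\tau$, let $\tilde\tau$ be its extension multiplied by a fixed cutoff function of $z$, equal to $1$ near $0$ and supported in $[0,z_0)$. For a smooth function $f$, we set in $\Omega$
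\begin{equation}\label{layer}
L[\tau,f]=\curl\Big(\Big(\int_0^zf\Big)\,\tilde\tau\times n\Big)=f(z)\,\tilde\tau+\Big(\int_0^zf\Big)\curl(\tilde\tau\times n),
\end{equation}
and $L[\tau,f]=0$ in $\Sc$. This field belongs to $H$ and its trace is $f(0)\tau$.

\subsection{Weak solutions}
A \emph{control} is a function $w\in C^\infty([0,T];\R^m)$ with $w(0)=0$. A \emph{lifting} of $w$ is a field $E=\sum_jw_jP_{\chi_j}+k$, where $k(t)\in H$ vanishes in $\Sc$, $k$ is smooth and compactly supported in $[0,T]\times\overline\Omega$, $k(0)=0$, and $k=\sum_jw_j\sigma_{\chi_j}$ on $\pO$. Thus $E-E_S=v_*$ on $\pO$. The \emph{standard} lifting is given by $k=\sum_jw_jL[\sigma_{\chi_j},1]$.

\begin{definition}\label{weak}
A field $v$ is a weak (Leray--Hopf) solution with initial datum $v_0\in H$ if $U=v-E$ belongs to $C_w([0,T];H)\cap L^2(0,T;V)$, if $U(0)=v_0$, and if for all $t\in[0,T]$ and $\varphi\in C^1([0,T];V_1)$
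\begin{gather}
\mathcal N_t(\varphi):=\Big[\langle v,\varphi\rangle\Big]_0^t-\int_0^t\big(\langle v,\partial_t\varphi\rangle-\mu a(v,\varphi)+b(v,v,\varphi)\big)=0,\label{wf}\\
\frac12\|U(t)\|^2+\mu\int_0^t\|\nabla U\|^2\le\frac12\|v_0\|^2+\int_0^tG_E(U),\label{ei}
\end{gather}
where
\[
G_E(U)=-\langle\partial_tE,U\rangle-\mu a(E,U)+b(E,E,U)-b(U,U,E)-\frac12\int_{\pO}(v_*\cdot n)|U_S|^2 .
\]
\end{definition}

Identity \eqref{wf} is obtained by multiplying \eqref{s1} by $\varphi$ and using Newton's laws. The velocity $\xi=\xi_v=(l,r)$ is continuous in time, and it determines $g$ through \eqref{s5}.

The definition does not depend on the lifting. Indeed, by expanding $v=U+E$ and using \eqref{skew}, we see that \eqref{ei} is equivalent to the energy inequality
\[
\frac12\|v(t)\|^2+\int_0^t\Big(\mu a(v,v)+\frac12\int_{\pO}(v_*\cdot n)|v|^2\Big)\le\frac12\|v_0\|^2+\mathcal N_t(E),
\]
and $\mathcal N_t$ vanishes on the difference of two liftings.

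Let $\|w\|_{C^1}=\max(\|w\|_\infty,\|w'\|_\infty)$, and suppose that
\begin{equation}\label{past}
\max\big(t_0,\ \|v_0\|,\ \|w\|_{C^1([0,t_0])}\big)\le M .
\end{equation}
For the standard lifting, $(1+|y|)(|E|+|\nabla E|)$ is bounded in $L^2(\Omega)\cap L^\infty(\Omega)$, so that on $[0,t_0]$
\begin{equation}\label{Gbound}
|G_E(U)|\le\frac\mu2\|\nabla U\|^2+M'(1+\|U\|^2).
\end{equation}
By Gronwall's lemma, after increasing $M'$,
\begin{equation}\label{apriori}
\frac12\|v_0\|^2+\int_0^{t_0}|G_E(U)|\le M'.
\end{equation}
The number $M'$ depends only on $M$, $\mu$, the vehicle and the profiles $\chi_j$.

Weak solutions are not known to depend continuously on the control. The following substitute is proved in the Appendix.

\begin{proposition}\label{galerkin}
Let $T>0$ and $v_0\in H$. There are maps $w\mapsto\xi^\nu[w]\in C([0,T];\R^6)$, $\nu\in\mathbb N$, defined on the set of controls, with the following properties.
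\begin{enumerate}
\item[(i)] Each map is continuous for the $C^1$ norm.
\item[(ii)] The functions $\xi^\nu[0]$ are uniformly bounded. If $w=0$ on $[0,t_0]$, then $\xi^\nu[w]=\xi^\nu[0]$ on $[0,t_0]$.
\item[(iii)] If $w^\nu$ tends in $C^1$ to a control $w$, then a subsequence of $\xi^\nu[w^\nu]$ converges uniformly to $\xi_v$, where $v$ is a weak solution with datum $v_0$ and control $w$.
\end{enumerate}
\end{proposition}

\section{Control properties of the vehicle}

\begin{definition}
System \eqref{s1}--\eqref{s6} is \emph{globally controllable in any time} if, for all $T>0$, $v_0\in H$, $g_0,g_T\in\mathrm{SE}(3)$ and $\xi_T\in\R^6$, there are a control $w$ and a weak solution with $v(0)=v_0$ and $g(0)=g_0$ such that
\[
g(T)=g_T,\qquad (l,r)(T)=\xi_T .
\]
\end{definition}

If $v$ is a solution with viscosity $\mu$, then $\eps v(\eps t,y)$ is a solution with viscosity $\eps\mu$, with the same profiles and the same path in $\mathrm{SE}(3)$. The above property is therefore independent of $\mu$, and \emph{we take $\mu=1$ in this section}.

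\subsection{Short pulses}
Let $\chi\in\operatorname{span}(\chi_1,\dots,\chi_m)$ and $0<\eps\le\delta\le1$. We say that a control $w$ performs a \emph{pulse} on $[t_0,t_0+\eps\delta]$ if it vanishes near $t_0$, satisfies \eqref{past}, and if for $0\le s\le\delta$
\begin{equation}\label{pulse}
v_*(t_0+\eps s)=\eps^{-1}\omega(s)\chi,\qquad 0\le\omega\le2,\qquad|\omega'|\le20/\eps .
\end{equation}
Given a weak solution, we then define $u(s)\in H$ by
\begin{equation}\label{defu}
\eps v(t_0+\eps s)=\omega(s)P+u(s).
\end{equation}
The left-hand side is a solution with viscosity $\eps$, and $u=u_S+\omega\sigma$ on $\pO$ for almost every $s$.

The dependence of the constants matters. We let $\chi$ range over a set $\mathcal B$ of profiles, bounded in $C^4$, on which
\begin{equation}\label{class}
\|\chi_n\|_{L^2(\pO)}\le K_0,\qquad\|\sigma_\chi\|_{L^\infty(\pO)}\le\eta\le1 .
\end{equation}
\begin{itemize}
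\item $K$ denotes constants that depend only on the vehicle and on $K_0$.
\item $K'$ denotes constants that may also depend on $\eta$ and $\mathcal B$.
\item A statement holds \emph{for short pulses} if there is $\delta_0>0$, depending on the same data as $K'$, with the following property. For each $\delta\le\delta_0$, each $M$ and each choice of $\chi_1,\dots,\chi_m$, there is $\eps_0>0$ such that the statement holds for all $\eps\le\eps_0$, all pulses under consideration and \emph{all} weak solutions.
\end{itemize}

The first estimate uses a lifting whose thickness is the viscosity, as in the background flow method of Hopf and of Doering and Constantin \cite{DC}. It is of the same nature as the bounds on layer separation of Vasseur and Yang \cite{VY}.

\begin{lemma}\label{energy}
There is $\eta_0\in(0,1]$, depending only on the vehicle and on $K_0$, such that if $\eta\le\eta_0$, then for short pulses
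\begin{equation}\label{en}
\|u(0)\|^2\le2M'\eps^2,\qquad\sup_{[0,\delta]}\|u\|^2+\eps\int_0^\delta\|\nabla u\|^2\le K\eta^2\delta .
\end{equation}
\end{lemma}

\begin{proof}
The first bound follows from \eqref{ei} and \eqref{apriori}. Fix $f_0\in C_c^\infty([0,1))$ with $f_0(0)=1$ and $\int_0^1f_0=0$. The field $k=L[\sigma,f_0(\cdot/\eps)]$ vanishes outside $\Omega_\eps=\{0<z<\eps\}$. For small $\eps$, by \eqref{layer}, \eqref{NtD} and \eqref{class},
\[
|k|+\eps|\nabla k|\le K\eta,\qquad\|P\|_{L^2(\Omega_\eps)}+\|P_S\|_{L^2(\Omega_\eps)}\le K\sqrt\eps .
\]
For $U\in V$, Poincar\'e's inequality along the normals gives
\[
\|U-U_S\|_{L^2(\Omega_\eps)}\le K\eps\|\nabla U\|,\qquad\|U\|_{L^2(\Omega_\eps)}\le K\big(\sqrt\eps\,\|U\|+\eps\|\nabla U\|\big).
\]

We apply \eqref{ei} with the lifting that is standard on $[0,t_0]$ and equal to $\eps^{-1}\omega(P+k)$ during the pulse. In the rescaled variables, with $U=u-\omega k$, we obtain from \eqref{apriori}
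\[
\frac12\|U(s)\|^2+\eps\int_0^s\|\nabla U\|^2\le M'\eps^2+\int_0^sG ,
\]
where, by Lemma \ref{potential} and \eqref{skew},
\begin{align*}
G={}&-\omega'\langle k,U\rangle-\eps\omega\,a(k,U)+\omega^2b(P,k,U)+\omega^2b(k,P+k,U)\\
&+\omega\,b(U,k,U)-\omega\,b(U,U,P)-\frac\omega2\int_{\pO}\chi_n|U_S|^2 .
\end{align*}
By the preceding bounds, each term of the first line is at most $K\eta(\sqrt\eps\|\nabla U\|+\|U\|)$. Next, $|b(U,k,U)|\le K\eta\eps\|\nabla U\|^2+K\|U\|^2$. The last two terms are at most $K'\|U\|^2$. If $\eta_0$ is small enough, it follows that
\[
G\le\frac\eps2\|\nabla U\|^2+K\eta^2+K'\|U\|^2 .
\]
When $K'\delta\le1$ and $M'\eps^2\le\eta^2\delta$, Gronwall's lemma gives the second bound in \eqref{en} for $U$. It holds for $u$ as well, since $\|k\|^2\le K\eta^2\eps$ and $\eps\|\nabla k\|^2\le K\eta^2$.
\end{proof}

\subsection{From pulses to exact controllability}
We identify $\R^6$ with the Lie algebra of $\mathrm{SE}(3)$, so that \eqref{s5} reads $g'=g\xi$. The exponential map is onto, and every compact set is contained in the image of a bounded set. Let $\log:\mathrm{SE}(3)\to\R^6$ be a continuous map which coincides near the identity with the local inverse of $\exp$. For short paths, the logarithm of the displacement differs from $\int\xi$ by $O\big((\int|\xi|)^2\big)$. Hence there is $d_0>0$ such that, if $d\le d_0$ and $\int_t^{t'}|\xi|\le4d$, then $Y=\log(g(t)^{-1}g(t'))$ satisfies
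\begin{equation}\label{log}
g(t')=g(t)\exp Y,\qquad\Big|Y-\int_t^{t'}\xi\Big|\le\frac d{10}.
\end{equation}

Let $I=[-1,1]^6$. The next result shows that it is enough to steer with a fixed relative accuracy. As in \cite{GR,GKS}, the remaining error is removed by a topological argument.

\begin{proposition}\label{steer}
Let $d\in(0,d_0]$ and $d',\delta>0$. Suppose that for each small $\eps$ we are given two families $w^{\eps,F}$ and $\hat w^{\eps,F}$ in $C^\infty([0,\eps\delta];\R^m)$, continuous in $F\in I$ for the $C^1$ norm. Suppose that these functions vanish near $0$, and that $w^{\eps,F}$ also vanishes near $\eps\delta$.

Assume the following for each $M$ and all sufficiently small $\eps$. If a control vanishes near $t_0$, satisfies \eqref{past}, and is the translate of $w^{\eps,F}$ or of $\hat w^{\eps,F}$ on $[t_0,t_1]=[t_0,t_0+\eps\delta]$, then every weak solution satisfies
\begin{equation}\label{st1}
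\int_{t_0}^{t_1}|\xi|\le2d,\qquad\Big|\int_{t_0}^{t_1}\xi-dF\Big|\le\frac d{10},
\end{equation}
and, in the case of $\hat w^{\eps,F}$,
\begin{equation}\label{st2}
|\eps\xi(t_1)-d'F|\le\frac{d'}{10}.
\end{equation}
Then the system is globally controllable in any time. If the two families coincide, the control can be taken in $C_c^\infty((0,T);\R^m)$.
\end{proposition}

\begin{proof}
\textbf{Step 1: A family of controls.}
Let $g^\nu[w]$ solve $g'=g\,\xi^\nu[w]$ with $g(0)=g_0$. By Proposition \ref{galerkin}(ii), there is $R$ such that, for all $\nu$ and all $t\le T$, the element $g^\nu[0](t)^{-1}g_T$ is the exponential of a vector of norm at most $R$. Fix an integer $N\ge\max(3,10R/d)$.

We choose $\eps_1,\dots,\eps_N$ successively. Set $M_1=\max(T,\|v_0\|)$. Given $M_k$, take $\eps_k$ so small that the assumption holds with $M=M_k$, that $\eps_k\delta<T/N$, and that $\eps_k|\xi_T|\le d'/10$. Then set $M_{k+1}=\max(M_k,\sup_F\|w^{\eps_k,F}\|_{C^1})$.

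Let $t_N=T$ and $t_{k-1}=t_k-\eps_k\delta$, so that $t_0>0$. For $\mathbf F=(F_1,\dots,F_N)\in I^N$, let $w_{\mathbf F}$ be the control equal to $0$ on $[0,t_0]$, to the translate of $w^{\eps_k,F_k}$ on $[t_{k-1},t_k]$ for $k<N$, and to the translate of $\hat w^{\eps_N,F_N}$ on $[t_{N-1},T]$. Finally, choose $X^\nu$ with
\[
g^\nu[0](t_0)\exp(NX^\nu)=g_T,\qquad|X^\nu|\le d/10 .
\]

\textbf{Step 2: A fixed point.}
To a trajectory $(g,\xi)$ and a vector $X$ we associate the defects
\begin{align*}
\Delta_k&=\big(\log(g(t_{k-1})^{-1}g(t_k))-X\big)/d,\qquad1\le k\le N-2,\\
\Delta_{N-1}&=\big(\log(g(t_{N-2})^{-1}g(T))-2X\big)/d,\\
\Delta_N&=\eps_N(\xi(T)-\xi_T)/d'.
\end{align*}
Let $\Delta_k^\nu(\mathbf F)$ be the defects of $(g^\nu[w_{\mathbf F}],\xi^\nu[w_{\mathbf F}])$ and $X^\nu$. They are continuous in $\mathbf F$. Let $\Pi$ be the coordinatewise projection of $\R^6$ onto $I$. Brouwer's theorem provides $\mathbf F^\nu\in I^N$ such that $F_k^\nu=\Pi(F^\nu_k-\Delta_k^\nu(\mathbf F^\nu))$ for all $k$.

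Along a subsequence, $\mathbf F^\nu\to\mathbf F$ and $X^\nu\to X$. By Proposition \ref{galerkin}(ii) and (iii), there is a weak solution with control $w_{\mathbf F}$ such that $g(t_0)\exp(NX)=g_T$ and whose defects satisfy
\[
F_k=\Pi(F_k-\Delta_k),\qquad1\le k\le N.
\]

\textbf{Step 3: The defects vanish.}
The last identity gives $\Delta_k=0$ as soon as $|F_k-\Delta_k|\le1$. By \eqref{st2}, $|F_N-\Delta_N|\le1/5$. Hence $\Delta_N=0$ and $|F_N|\le1/5$. By \eqref{st1} and \eqref{log},
\[
|F_k-\Delta_k|\le\tfrac3{10}\quad(k\le N-2),\qquad|F_{N-1}+F_N-\Delta_{N-1}|\le\tfrac12 .
\]
Thus all the defects vanish. This means that $\xi(T)=\xi_T$ and $g(T)=g(t_0)\exp(NX)=g_T$.
\end{proof}

From now on, $\beta\in C^\infty(\R;[0,1])$ is a fixed function with $\beta=0$ on $(-\infty,1/10]$, $\beta=1$ on $[1,\infty)$ and $|\beta'|\le2$.

As a first application, consider the $6\times m$ matrix $C$ with columns $C(\chi_j)$. For normal profiles, it is the matrix $C$ of \cite{LR1}, where $\operatorname{rank}C=6$ is shown to characterize the controllability of the linearized potential model.

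\begin{theorem}\label{six}
If $\operatorname{rank}C=6$, then system \eqref{s1}--\eqref{s6} is globally controllable in any time.
\end{theorem}

\begin{proof}
Choose a linear map $F\mapsto\chi_F\in\operatorname{span}(\chi_j)$ with $\J^{-1}C(\chi_F)=F$. For small $\gamma>0$, the set $\mathcal B=\{\gamma\chi_F;\ F\in I\}$ satisfies \eqref{class} with $K_0=1$ and $\eta=\eta_0$. Define $w^{\eps,F}$ and $\hat w^{\eps,F}$ by \eqref{pulse} with $\chi=\gamma\chi_F$, taking respectively $\omega(s)=\beta(s/\eps)\beta((\delta-s)/\eps)$ and $\omega(s)=\beta(s/\eps)$. By \eqref{defu} and Lemma \ref{energy}, for short pulses
\[
|\eps\xi(t_0+\eps s)-\gamma\omega(s)F|\le K\sqrt\delta .
\]
For small $\delta$, Proposition \ref{steer} applies with $d=\gamma\delta$ and $d'=\gamma$.
\end{proof}

\subsection{Toy problem}
With one input, the potential flow moves the vehicle in at most one direction, so we must use the boundary layer. Consider first a flat wall $\{Z=0\}$ through which fluid is blown with speed $cW(\theta)$, where $c>0$, $\theta$ is the time, and
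\[
W(\theta)=W_\alpha(\theta)=1+\sum_{k=1}^6\alpha_k\cos k\theta,\qquad|\alpha|\le\tfrac16 .
\]
The tangential velocity obeys $f_\theta+cWf_Z=f_{ZZ}$. If $f=W$ at the wall, the mean rate at which tangential momentum enters the fluid is the mean of $-Wq_Z(\cdot,0)$, where $q$ is a periodic decaying solution of the adjoint equation with $q(\theta,0)=1$. Layers with oscillating transpiration are classical; see for instance \cite{Messiha}. We only need an approximate adjoint solution. Set
\[
\Theta_0(c)=c,\qquad\Theta_k(c)=\frac{c^2}{4k}\operatorname{Im}\sqrt{c^2+4ik}\quad(1\le k\le6),\qquad\Theta^\alpha=\Theta_0+\sum_{k=1}^6\alpha_k^2\Theta_k .
\]

\begin{lemma}\label{toy}
For each $c>0$ and $|\alpha|\le1/6$, there is a smooth function $q=q^{c,\alpha}(\theta,Z)$ on $\R\times[0,\infty)$, $2\pi$-periodic in $\theta$, such that $q(\theta,0)=1$ and
\begin{gather}
|q|+|q_\theta|+|q_Z|\le K_ce^{-cZ/2},\qquad|q_\theta+cWq_Z+q_{ZZ}|\le K_c|\alpha|^3e^{-cZ/2},\label{t1}\\
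\Big|\frac1{2\pi}\int_0^{2\pi}W(\theta)\,q_Z(\theta,0)\,d\theta+\Theta^\alpha(c)\Big|\le K_c|\alpha|^3,\label{t2}
\end{gather}
where $K_c$ depends only on $c$. Moreover, $\Theta_0,\dots,\Theta_6$ are linearly independent on $(0,\infty)$.
\end{lemma}

\begin{proof}
Let $\mathcal L=\partial_\theta+c\partial_Z+\partial_Z^2$ and $\lambda_k=(c+\sqrt{c^2-4ik})/2$ for $k\in\mathbb Z$. Then $\operatorname{Re}\lambda_k\ge c$ and $\mathcal Le^{ik\theta-\lambda_kZ}=0$. We take $q=q_0+q_1+q_2$, where $q_0=e^{-cZ}$ and
\[
\mathcal Lq_j=-c(W-1)\partial_Zq_{j-1},\qquad q_j(\theta,0)=0\qquad(j=1,2).
\]
The first equation is solved by
\[
q_1=\sum_{k=1}^6\alpha_k\operatorname{Re}\Big(\frac{c^2}{ik}\,e^{ik\theta}\big(e^{-cZ}-e^{-\lambda_kZ}\big)\Big).
\]
The second one involves finitely many Fourier modes in $\theta$. For each mode, we take the particular solution given by the method of undetermined coefficients, and we add a multiple of $e^{-\lambda_kZ}$ to meet the boundary condition. The resulting $q_2$ is quadratic in $\alpha$, and it is $O(e^{-cZ/2})$ together with its derivatives. The residual in \eqref{t1} equals $c(W-1)\partial_Zq_2$, which proves \eqref{t1}.

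Integrating the equation for $q_j$ in $\theta$ and $Z$ shows that $\partial_Zq_j(\cdot,0)$ has mean zero for $j=1,2$. Up to $O(|\alpha|^3)$, the mean of $-Wq_Z(\cdot,0)$ is therefore the mean of $c-(W-1)\partial_Zq_1(\cdot,0)$, which is
\[
c-\sum_{k=1}^6\alpha_k^2\,\frac{c^2}{2k}\operatorname{Im}\lambda_k=\Theta^\alpha(c).
\]

Finally, for $c^2>24$ and $1\le k\le 6$,
\[
\Theta_k(c)=c\sum_{j\ge0}(-1)^j\binom{1/2}{2j+1}\Big(\frac{4k}{c^2}\Big)^{2j},
\]
and none of these binomial coefficients is zero. If $\sum_{k=0}^6x_k\Theta_k=0$, then $\sum_{k=1}^6x_kk^{2j}=0$ for all $j\ge1$. Hence $x_1=\dots=x_6=0$, and then $x_0=0$.
\end{proof}

By Lemma \ref{toy}, we can fix once and for all numbers $0<c_1<\dots<c_7$ such that
\begin{equation}\label{inv}
\det\big(\Theta_k(c_j)\big)_{0\le k\le6,\ 1\le j\le7}\neq0 .
\end{equation}
We set $\Sigma=\{0,\pm c_1,\dots,\pm c_7\}$ and, from now on, $K_0=1+c_7|\pO|^{1/2}$.

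\subsection{Thrust of a modulated jet}
We consider the pulses \eqref{pulse} with
\begin{equation}\label{omega}
\omega(s)=W_\alpha(s/\eps)\,\beta(s/\eps)\,\beta((\delta-s)/\eps),\qquad|\alpha|\le\tfrac16 .
\end{equation}
Lemma \ref{energy} gives only $\xi_u=O(\eta\sqrt\delta)$. The next result shows that $\xi_u$ is of order $\eta\delta$, and identifies its main part.

\begin{proposition}\label{thrust}
Let $\eta\le\eta_0$, and let $\kappa:\pO\to\Sigma$ be measurable. Let $\mathcal B$ be a set of profiles, bounded in $C^4$, on which
\[
\|\chi_n-\kappa\|_{L^2(\pO)}\le\eta,\qquad\|\sigma_\chi\|_{L^\infty(\pO)}\le\eta .
\]
Then, for short pulses of the form \eqref{omega}, for all $s_*\in[0,\delta]$ and $1\le i\le6$,
\begin{equation}\label{formula}
\Big|\big(\J\xi_u(s_*)\big)_i-s_*\int_{\{\kappa>0\}}\Theta^\alpha(\kappa)\,\sigma\cdot\tau_i\Big|\le K\delta\big(\eta^{4/3}+\eta|\alpha|^3\big).
\end{equation}
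The constant $K$ depends only on the vehicle, while $\delta_0$ and $\eps_0$ may also depend on $\kappa$.
\end{proposition}

\begin{proof}
Condition \eqref{class} holds, so Lemma \ref{energy} applies, and we may assume that $\|u\|\le1$. The constants $K'$ may now depend on $\kappa$. We call a quantity \emph{negligible} if it is bounded by $K'\delta^{3/2}$ plus a term that tends to $0$ with $\eps$, uniformly over the pulses and the solutions, when $\delta$ and $M$ are fixed. For short pulses, such a quantity is at most $\delta\eta^{4/3}$. Let
\[
\mathcal E(s)=\|u(s)\|+\eps\|\nabla u(s)\|.
\]
By \eqref{en}, $K'\int_0^\delta\mathcal E$ is negligible.

\textbf{Step 1: The test function.}
In view of \eqref{impulse}, we would like to use $\Xi_i$ as a test function. We remove its jump by a corrector, as in Kato's argument \cite{Kato}, but we adapt the corrector to the flow through the wall.

By applying the heat semigroup of $\pO$ for a short time to the functions $1_{\{\kappa=c\}}$, we obtain a smooth partition of unity $(\zeta_c)_{c\in\Sigma}$ such that, for all $\chi\in\mathcal B$,
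\begin{equation}\label{part}
\|\zeta_c-1_{\{\kappa=c\}}\|_{L^1(\pO)}\le\eta,\qquad\|\zeta_c(\chi_n-c)\|_{L^2(\pO)}\le2\eta .
\end{equation}
Let $\ell=\eta^{2/3}\delta$, and assume that $\eps\le\ell$. For $0\le s\le s_*$, define
\[
q_c(s,z)=\begin{cases}q^{c,\alpha}(s/\eps,z/\eps)&\text{if }c>0,\\[1mm]
\beta\Big(2-\ell^{-1}\big(z+c\int_s^{s_*}\omega\big)\Big)&\text{if }c\le0.\end{cases}
\]
In both cases $q_c(s,0)=1$, and
\begin{equation}\label{qb}
|q_c|+(z+\eps)|\partial_zq_c|+\int_0^\infty|\partial_sq_c|\,dz\le K'.
\end{equation}
Set $L_c=L[\zeta_c\tau_i,q_c(s,\cdot)]$ and $\varphi=\Xi_i-\sum_cL_c$. The field $\varphi$ has no jump across $\pO$, so that $\varphi\in C^1([0,s_*];V_1)$. By \eqref{wf}, \eqref{skew} and Lemma \ref{potential},
\[
\Big[\langle u,\varphi\rangle\Big]_0^{s_*}=\int_0^{s_*}\mathcal R(\varphi),\qquad
\mathcal R(\varphi)=\langle u,\partial_s\varphi\rangle-\eps a(u,\varphi)+b(\omega P+u,u,\varphi)-\omega\,b(u,\varphi,P).
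\]
The linear expression $\mathcal R$ makes sense for $\Xi_i$ and for each $L_c$ separately, and $|\mathcal R(\Xi_i)|\le K'\mathcal E$. The term $\langle u(0),\varphi(0)\rangle$ is negligible by \eqref{en}. Thus, up to negligible terms,
\begin{equation}\label{balance}
\big(\J\xi_u(s_*)\big)_i=\sum_{c\in\Sigma}\Big(\langle u,L_c\rangle(s_*)-\int_0^{s_*}\mathcal R(L_c)\Big).
\end{equation}

\textbf{Step 2: Computation of $\mathcal R(L_c)$.}
Write $q=q_c$ and $\tau=\zeta_c\tau_i$, and note that $|\tau|\le K\zeta_c$. In this step, $O(X)$ stands for a quantity bounded by $K'X$. By \eqref{layer} and \eqref{qb}, we have in the collar
\[
L_c=O(1),\qquad\partial_sL_c=q_s\tilde\tau+O(1),\qquad\partial_jL_c=q_z\,n_j\,\tilde\tau+O(1).
\]
In particular,
\[
-\eps a(u,L_c)=-\eps\int_\Omega q_z\big((n\cdot\nabla)u\cdot\tilde\tau+(\tilde\tau\cdot\nabla)u\cdot n\big)+O(\mathcal E).
\]
We integrate both terms by parts. Since $\tilde\tau\cdot n=0$, the second one produces neither a boundary term nor a derivative of $q_z$. Using $\eps q_z=O(1)$, and $u=u_S+\omega\sigma$ on $\pO$, we find
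\[
-\eps a(u,L_c)=\eps\omega\,q_z(s,0)\int_{\pO}\sigma\cdot\tau+\eps\int_\Omega q_{zz}\,u\cdot\tilde\tau+O(\mathcal E).
\]
Next, $(P-P_S)\cdot n=\chi_n+O(z)$ and $zq_z=O(1)$. Hence
\[
b(\omega P+u,u,L_c)=\int_\Omega q_z\big(\omega\chi_n+(u-u_S)\cdot n\big)\,u\cdot\tilde\tau+O(\mathcal E).
\]
Finally, $b(u,L_c,P)=O(\mathcal E)$. Altogether,
\begin{equation}\label{RL}
\mathcal R(L_c)=\eps\omega\,q_z(s,0)\int_{\pO}\zeta_c\,\sigma\cdot\tau_i+A_c+B_c+O(\mathcal E),
\end{equation}
where
\[
A_c=\int_\Omega(q_s+\omega\chi_nq_z+\eps q_{zz})\,u\cdot\tilde\tau,\qquad B_c=\int_\Omega q_z\big((u-u_S)\cdot n\big)\,u\cdot\tilde\tau .
\]
No derivative of $\chi$ or of $\zeta_c$ appears in $A_c$ and $B_c$. This is why they can be estimated with constants of type $K$.

\textbf{Step 3: The case $c>0$.}
Let $\varrho(z)=\eps^{-1}e^{-c_1z/(2\eps)}$ and $Y(s)^2=\int_{\{0<z<z_0\}}\varrho\,|u|^2$. For $y\in\pO$,
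\[
|u(y+zn)|^2\le2|u(y)|^2+2z\int_0^{z_0}|\nabla u(y+z'n)|^2\,dz'.
\]
Hence $Y^2\le K(\eta^2+\|u\|^2+\eps\|\nabla u\|^2)$, and \eqref{en} gives
\begin{equation}\label{Y}
\int_0^\delta Y^2\le K\eta^2\delta .
\end{equation}
We have $\omega(s)=W_\alpha(s/\eps)$ outside $\mathcal T=[0,\eps]\cup[\delta-\eps,\delta]$. Therefore, by \eqref{t1},
\[
|q_s+\omega\chi_nq_z+\eps q_{zz}|\le K\varrho(z)\big(|\alpha|^3+|\chi_n-c|+1_{\mathcal T}(s)\big),\qquad|q_z|\le K\varrho(z).
\]
The Cauchy--Schwarz inequality and \eqref{part} yield
\[
|A_c|\le K\big(|\alpha|^3+\eta+1_{\mathcal T}\big)Y,\qquad|B_c|\le K\big(Y^2+\|u\|^2\big).
\]
With \eqref{Y}, we obtain
\[
\int_0^{s_*}\big(|A_c|+|B_c|\big)\le K\delta\big(\eta|\alpha|^3+\eta^2\big)+K\sqrt\eps .
\]
For the first term in \eqref{RL}, periodicity and \eqref{t2} give
\[
\Big|\int_0^{s_*}\eps\omega\,q_z(s,0)\,ds+s_*\Theta^\alpha(c)\Big|\le K\big(\delta|\alpha|^3+\eps\big),
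\]
while \eqref{part} gives
\[
\Big|\int_{\pO}\zeta_c\,\sigma\cdot\tau_i-\int_{\{\kappa=c\}}\sigma\cdot\tau_i\Big|\le K\eta^2 .
\]
Moreover $\|L_c\|\le K'\sqrt\eps$. The contribution of $c$ to \eqref{balance} is thus $s_*\Theta^\alpha(c)\int_{\{\kappa=c\}}\sigma\cdot\tau_i$, up to negligible terms and an error at most $K\delta(\eta|\alpha|^3+\eta^2)$.

\textbf{Step 4: The case $c\le0$.}
Now $q_z(s,0)=0$ and $q_s+c\,\omega q_z=0$. For each $s$, the functions $\ell q_z$ and $\ell^2q_{zz}$ are bounded by $K$ and supported in an interval of length $\ell$. By \eqref{part} and \eqref{en},
\begin{gather*}
|A_c|\le K\big(\eta\,\ell^{-1/2}+\eps\,\ell^{-3/2}\big)\|u\|\le K\eta^{5/3}+K\eps\,\ell^{-3/2},\\
|B_c|\le K\ell^{-1}\|u\|^2\le K\eta^{4/3}.
\end{gather*}
Since $q(s_*,z)=0$ for $z\ge2\ell$, formula \eqref{layer} gives $\|L_c(s_*)\|\le K\sqrt\ell+K'\ell$, whence
\[
|\langle u,L_c\rangle(s_*)|\le K\eta^{4/3}\delta+K'\delta^{3/2}.
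\]
The contribution of $c$ to \eqref{balance} is therefore at most $K\delta\eta^{4/3}$, up to negligible terms. Summing over $c\in\Sigma$, we obtain \eqref{formula}.
\end{proof}

\subsection{Controllability with one input}
To use \eqref{formula} with a profile supported in a small patch, we need the following fact.

\begin{lemma}\label{indep}
The fields $\tau_1,\dots,\tau_6$ are linearly independent on every nonempty open set $\Gamma_0\subset\pO$.
\end{lemma}

\begin{proof}
Suppose that $\sum_i\xi_i\tau_i=0$ on $\Gamma_0$, with $\xi=(l,r)$, and let $\phi=\sum_i\xi_i\phi_i$. Then
\begin{equation}\label{cauchy}
\nabla\phi=l+r\times y\quad\text{on }\Gamma_0 .
\end{equation}
By uniqueness in the Cauchy problem, a harmonic function whose gradient vanishes on $\Gamma_0$ is constant in the connected set $\Omega$.

If $r=0$, then $\phi-l\cdot y$ is constant. As $\phi$ vanishes at infinity, $l=0$.

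Suppose that $r\neq0$. By \eqref{cauchy}, the circulation of $l+r\times y$ along small loops in $\Gamma_0$ is zero, so Stokes' formula gives $r\cdot n=0$ on $\Gamma_0$. We may thus differentiate \eqref{cauchy} in the direction $r$, which yields $\nabla(r\cdot\nabla\phi)=r\times r=0$ on $\Gamma_0$. Hence $r\cdot\nabla\phi$ is constant in $\Omega$, and this constant is $0$. It follows that $\phi$ vanishes on every line parallel to $r$ that does not meet $\Sc$, and $\phi\equiv0$ by analyticity. Then $l+r\times y=0$ on the surface $\Gamma_0$, which is impossible when $r\ne0$.
\end{proof}

We can now state and prove the main result of the paper.

\begin{theorem}\label{main}
Let $(\Sc,m_0,J_0)$ be any vehicle, and let $\Gamma\subset\pO$ be any nonempty open set. There are a profile $\chi^*$ supported in $\Gamma$ and a number $\rho>0$ with the following property. For every profile $\chi$ with $\|\chi-\chi^*\|_{C^4}<\rho$ and every viscosity $\mu>0$, system \eqref{s1}--\eqref{s5} with
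\[
v_*(t,y)=w(t)\chi(y)
\]
is globally controllable in any time. More precisely, given $T>0$, $v_0\in H$, $(h_0,Q_0)$ and $(h_T,Q_T)$ in $\mathrm{SE}(3)$, and $(l_T,r_T)\in\R^6$, there are $w\in C_c^\infty((0,T);\R)$ and a weak solution starting from $(h_0,Q_0,v_0)$ such that
\[
(h,Q,l,r)(T)=(h_T,Q_T,l_T,r_T).
\]
\end{theorem}

\begin{proof}
The parameters are chosen in the following order: $\eta$, then $\chi^*$, then $\delta$, then $\rho$. Let $\Gamma_0$ be a small coordinate disk with $\overline{\Gamma_0}\subset\Gamma$. Let $0<\eta\le\eta_0$ satisfy $\sqrt2\,\eta^{1/9}\le1/6$. One more smallness condition on $\eta$, depending only on the vehicle and on $\Gamma_0$, will appear in Step 3.

\textbf{Step 1: Choice of the modulation.}
By \eqref{inv}, there are vectors $\Lambda_1,\dots,\Lambda_7\in\R^6$, bounded independently of $\eta$, such that
\[
\sum_{j=1}^7\Theta_k(c_j)\Lambda_j=e_k\quad(1\le k\le6),\qquad\sum_{j=1}^7\Theta_0(c_j)\Lambda_j=-\eta^{2/9}(e_1+\dots+e_6).
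\]
For $F\in I$, define $\alpha(F)$ by $\alpha_k=\eta^{1/9}\sqrt{1+F\cdot e_k}$. Then
\begin{equation}\label{mod}
\sum_{j=1}^7\Theta^{\alpha(F)}(c_j)\Lambda_j=\eta^{2/9}F,\qquad|\alpha(F)|^3\le3\eta^{1/3}.
\end{equation}
By Lemma \ref{indep}, the Gram matrix of the fields $\tau_i$ in $L^2(\Gamma_0)$ is invertible. Hence there are $\gamma_0>0$, independent of $\eta$, and fields $\pi_1,\dots,\pi_7\in\operatorname{span}(\tau_i)$ such that
\[
|\pi_j|\le\frac12,\qquad\frac1{14}\int_{\Gamma_0}\pi_j\cdot\tau_i=\gamma_0(\J\Lambda_j)_i .
\]

\textbf{Step 2: Construction of the profile.}
We divide $\Gamma_0$ into thinner and thinner stripes, to which we assign periodically the fourteen values $\pm c_j$. This gives functions $\kappa^\nu:\pO\to\Sigma$, vanishing outside $\Gamma_0$, such that
\[
1_{\{\kappa^\nu=c\}}\rightharpoonup\tfrac1{14}1_{\Gamma_0}\quad\text{weakly in }L^2(\pO),\quad\text{for all }c\in\Sigma\setminus\{0\}.
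\]
In particular $\kappa^\nu\rightharpoonup0$. Choose $f^\nu\in C_c^\infty(\Gamma_0)$ with $\|f^\nu-\kappa^\nu\|_{L^2}\to0$. The linear map
\[
C_c^\infty(\Gamma_0)\ni f\mapsto\Big(\int_{\pO}f,\ \int_{\pO}f\phi_1,\ \dots,\ \int_{\pO}f\phi_6\Big)\in\R^7
\]
has a linear right inverse on its range, and its value at $f^\nu$ tends to $0$. After a correction that tends to $0$ in $L^2$, we may assume that this value is $0$.

Let $\psi^\nu$ be harmonic in $\Omega$ with $\partial_n\psi^\nu=f^\nu$. By compactness, $f^\nu\to0$ in $H^{-1/2}(\pO)$, so that $\nabla\psi^\nu\to0$ in $L^2(\Omega)$. Since $\partial_n\psi^\nu=0$ outside $\Gamma_0$, boundary regularity shows that $\nabla\psi^\nu\to0$ uniformly on the compact subsets of $\pO\setminus\overline{\Gamma_0}$.

Pick $\zeta\in C_c^\infty(\Gamma)$ equal to $1$ near $\overline{\Gamma_0}$. Pick also smooth tangential fields $\pi^\nu$, supported in $\Gamma_0$, such that $|\pi^\nu|\le1/2$ and $\|\pi^\nu-\sum_j1_{\{\kappa^\nu=c_j\}}\pi_j\|_{L^1}\to0$. Then
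\[
\chi^\nu=\zeta\,\nabla\psi^\nu+\eta\,\pi^\nu
\]
is a profile supported in $\Gamma$. Its normal part is $f^\nu$, so $C(\chi^\nu)=0$, and its slip is $\eta\pi^\nu-(1-\zeta)\nabla\psi^\nu$. Consequently, for $\nu$ large, the pair $(\chi,\kappa)=(\chi^\nu,\kappa^\nu)$ satisfies
\begin{equation}\label{open}
\|\chi_n-\kappa\|_{L^2}<\eta,\qquad\|\sigma_\chi\|_{L^\infty}<\eta,\qquad
\max_{i,j}\Big|\int_{\{\kappa=c_j\}}\sigma_\chi\cdot\tau_i-\eta\gamma_0(\J\Lambda_j)_i\Big|<\eta^2 .
\end{equation}
We fix such a $\nu$, and we set $\chi^*=\chi^\nu$ and $\kappa=\kappa^\nu$. The inequalities \eqref{open} remain true for all the profiles $\chi$ in a $C^4$ ball $\mathcal B$ centered at $\chi^*$.

\textbf{Step 3: Steering.}
For $\chi\in\mathcal B$, let $w^{\eps,F}=\hat w^{\eps,F}$ be the pulse defined by \eqref{pulse} and \eqref{omega} with $\alpha=\alpha(F)$. Set $\gamma=\gamma_0\eta^{11/9}$. By Proposition \ref{thrust}, \eqref{mod} and \eqref{open}, we have for short pulses
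\[
|\xi_u(s)-\gamma sF|\le K\delta\,\eta^{4/3},\qquad0\le s\le\delta .
\]
Here $K$ depends only on the vehicle, and in particular not on $\eta$ or $\nu$. Since $4/3>11/9$, we may assume that $\eta$ was chosen at the outset so that $K\eta^{4/3}\le\gamma/40$.

We now fix $\delta\le\delta_0$ such that $d:=\gamma\delta^2/2\le d_0$, and we set $d'=\gamma\delta$. Since $C(\chi^*)=0$, there is $\rho>0$ such that $\|\chi-\chi^*\|_{C^4}<\rho$ implies $\chi\in\mathcal B$ and $2|\xi_{P_\chi}|\le\gamma\delta/40$. For such a profile, for each $M$ and all small $\eps$, \eqref{defu} gives
\[
|\eps\xi(t_0+\eps s)-\gamma sF|\le\frac{\gamma\delta}{20},\qquad0\le s\le\delta .
\]
Taking $s=\delta$ yields \eqref{st2}, and integrating over $[0,\delta]$ yields \eqref{st1}. The theorem follows from Proposition \ref{steer}.
\end{proof}

\begin{remark}
The uniqueness of Leray--Hopf solutions is not known for this system, even without control. As in \cite{CMS}, controllability therefore means that some solution satisfying the energy inequality reaches the target. Lemma \ref{energy} and Proposition \ref{thrust} hold for every such solution, and a selection is made only in Proposition \ref{steer}.
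\end{remark}

\begin{remark}
The profile $\chi^*$ has both a normal and a tangential part. We do not know whether Theorem \ref{main} holds for a generic profile, or for a purely normal one. The controls we construct are very large, and the final state of the fluid is not prescribed.
\end{remark}

\section{Examples}

\subsection{Solid of revolution}
In the inviscid model, the spin of an axisymmetric vehicle about its axis cannot be changed by any flow through the hull \cite[Section 4.1]{LR1}. The corresponding Kirchhoff potential vanishes, so $\operatorname{rank}C\le5$ for all profiles, and Theorem \ref{six} does not apply. Theorem \ref{main} does apply, because the thrust involves the jumps $\tau_i$ rather than the potentials. For the homogeneous unit ball, for instance, we have for $1\le i\le3$
\[
\phi_i=-\frac{y_i}{2|y|^3},\qquad\phi_{3+i}=0,\qquad\tau_i=-\tfrac32(R_i-y_i\,y),\qquad\tau_{3+i}=-R_{3+i}.
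\]
All three rotational potentials vanish, and yet one input controls the position, the attitude and the velocities of the ball.

\subsection{Ellipsoidal vehicle}
The ellipsoid with six tunnels of \cite[Section 4.2.2]{LR1} has normal profiles for which $C$ is diagonal and invertible. It was shown there to be locally controllable in a potential flow. By Theorem \ref{six}, the same hull with the same profiles is globally controllable in any time for the viscous system \eqref{s1}--\eqref{s6}. By Theorem \ref{main}, the six inputs can be replaced by one, with a suitable profile supported near any chosen point of the hull.

\section{Appendix}

\subsection{Proof of Proposition \ref{galerkin}}
The space $V_1$ is a separable Hilbert space, dense in $H$. Choose a sequence $(\varphi_j)$ in $V_1$, orthonormal in $H$, whose span is dense in $V_1$. Let $E$ be the standard lifting of $w$. We look for $v^\nu=E+U^\nu$, with $U^\nu(t)\in\operatorname{span}(\varphi_1,\dots,\varphi_\nu)$, such that
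\begin{equation}\label{gal}
\langle\partial_tv^\nu,\varphi_j\rangle+\mu a(v^\nu,\varphi_j)=b(v^\nu,v^\nu,\varphi_j),\qquad\langle U^\nu(0)-v_0,\varphi_j\rangle=0\qquad(j\le\nu).
\end{equation}
This is an ordinary differential system whose right-hand side is polynomial in $(U^\nu,w,w')$. Testing it with $U^\nu$ and using \eqref{skew}, we get
\begin{equation}\label{galen}
\frac12\frac d{dt}\|U^\nu\|^2+\mu\|\nabla U^\nu\|^2=G_E(U^\nu).
\end{equation}
By \eqref{Gbound}, the solution exists on $[0,T]$. It is bounded in $L^\infty(0,T;H)\cap L^2(0,T;V)$, uniformly in $\nu$ and for $w$ bounded in $C^1$. We set $\xi^\nu[w]=\xi_{v^\nu}$. Properties (i) and (ii) follow from this bound and from uniqueness and continuous dependence for ordinary differential equations.

To prove (iii), let $v^\nu=E^\nu+U^\nu$ correspond to $w^\nu$. By interpolation, $U^\nu\otimes U^\nu$ is bounded in $L^{4/3}(0,T;L^2)$. Since
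\[
|b(v,v,\varphi)|\le K\big(\|v\|^2+\|v\|_{L^4(\Omega)}^2\big)\|\varphi\|_{V_1},
\]
equation \eqref{gal} shows that $\frac d{dt}\langle U^\nu,\varphi_j\rangle$ is bounded in $L^{4/3}(0,T)$ for each $j$. By Ascoli's theorem and a diagonal argument, a subsequence of $U^\nu$ converges to some $U$ in $C_w([0,T];H)$ and weakly in $L^2(0,T;V)$. In particular, $\xi_{U^\nu}\to\xi_U$ uniformly. By Rellich's theorem, the convergence is strong in $L^2(0,T;L^2_{\rm loc})$. Hence $U^\nu\otimes U^\nu\rightharpoonup U\otimes U$ weakly in $L^{4/3}(0,T;L^2)$.

These convergences allow us to pass to the limit in $\int_0^tb(v^\nu,v^\nu,\varphi)$ and in $\int_0^tG_{E^\nu}(U^\nu)$, because $(1+|y|)\nabla\varphi$, $(1+|y|)E$ and $(1+|y|)\nabla E$ are bounded in $L^2(\Omega)$. Thus $v=E+U$ satisfies \eqref{wf}, first for finite combinations of the $\varphi_j$ with $C^1$ coefficients, and then for all test functions by density. Finally, \eqref{ei} follows for every $t$ from \eqref{galen} by weak lower semicontinuity. \qed

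\begin{thebibliography}{99}

\bibitem{BG} M.~Boulakia and S.~Guerrero. Local null controllability of a fluid-solid interaction problem in dimension 3. {\em J. Eur. Math. Soc.}, 15:825--856, 2013.

\bibitem{Coron} J.-M. Coron. On the controllability of the 2-D incompressible Navier--Stokes equations with the Navier slip boundary conditions. {\em ESAIM Control Optim. Calc. Var.}, 1:35--75, 1996.

\bibitem{CMS} J.-M. Coron, F.~Marbach, and F.~Sueur. Small-time global exact controllability of the Navier--Stokes equation with Navier slip-with-friction boundary conditions. {\em J. Eur. Math. Soc.}, 22:1625--1673, 2020.

\bibitem{DC} C.~R. Doering and P.~Constantin. Energy dissipation in shear driven turbulence. {\em Phys. Rev. Lett.}, 69:1648--1651, 1992.

\bibitem{Galdi99} G.~P. Galdi. On the steady self-propelled motion of a body in a viscous incompressible fluid. {\em Arch. Ration. Mech. Anal.}, 148:53--88, 1999.

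\bibitem{GaldiBook} G.~P. Galdi. {\em An Introduction to the Mathematical Theory of the Navier--Stokes Equations. Steady-State Problems}. Springer, New York, second edition, 2011.

\bibitem{GKS} O.~Glass, J.~J. Kolumb\'an, and F.~Sueur. External boundary control of the motion of a rigid body immersed in a perfect two-dimensional fluid. {\em Anal. PDE}, 13:651--684, 2020.

\bibitem{GR} O.~Glass and L.~Rosier. On the control of the motion of a boat. {\em Math. Models Methods Appl. Sci.}, 23:617--670, 2013.

\bibitem{HST} T.~Hishida, A.~L. Silvestre, and T.~Takahashi. A boundary control problem for the steady self-propelled motion of a rigid body in a Navier--Stokes fluid. {\em Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire}, 34:1507--1541, 2017.

\bibitem{Kato} T.~Kato. Remarks on zero viscosity limit for nonstationary Navier--Stokes flows with boundary. In {\em Seminar on Nonlinear Partial Differential Equations}, pages 85--98. Springer, New York, 1984.

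\bibitem{Kolumban} J.~J. Kolumb\'an. Control at a distance of the motion of a rigid body immersed in a two-dimensional viscous incompressible fluid. {\em J. Differential Equations}, 269:764--831, 2020.

\bibitem{LR1} R.~Lecaros and L.~Rosier. Control of underwater vehicles in inviscid fluids. I. Irrotational flows. {\em ESAIM Control Optim. Calc. Var.}, 20:662--703, 2014.

\bibitem{LR2} R.~Lecaros and L.~Rosier. Control of underwater vehicles in inviscid fluids. II. Flows with vorticity. arXiv:1605.09570, 2016.

\bibitem{Messiha} S.~A.~S. Messiha. Laminar boundary layers in oscillatory flow along an infinite flat plate with variable suction. {\em Proc. Cambridge Philos. Soc.}, 62:329--337, 1966.

\bibitem{NRS} \v S.~Ne\v casov\'a, A.~Roy, and A.~L. Silvestre. Steady motion of a self-propelled body in a viscous fluid: Dirichlet boundary conditions with nonzero flux. arXiv:2607.22492, 2026.

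\bibitem{STT} J.~San Mart\'in, T.~Takahashi, and M.~Tucsnak. A control theoretic approach to the swimming of microscopic organisms. {\em Quart. Appl. Math.}, 65:405--424, 2007.

\bibitem{SV} M.~Sigalotti and J.-C. Vivalda. Controllability properties of a class of systems modeling swimming microscopic organisms. {\em ESAIM Control Optim. Calc. Var.}, 16:1053--1076, 2010.

\bibitem{Silvestre} A.~L. Silvestre. On the self-propelled motion of a rigid body in a viscous liquid and on the attainability of steady symmetric self-propelled motions. {\em J. Math. Fluid Mech.}, 4:285--326, 2002.

\bibitem{VY} A.~F. Vasseur and J.~Yang. Layer separation of the 3D incompressible Navier--Stokes equation in a bounded domain. arXiv:2303.05236, 2023.

\end{thebibliography}
\end{document}
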